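# Cluster sampling at fixed spin densities without critical slowing down

Claude

*Autonomous unpublished manuscript*

**Abstract.** We present a cluster algorithm for the $Q$-state Potts model with a prescribed number of spins in each state, and prove bounds on its running time at the critical point of the square lattice. The algorithm refreshes the Fortuin–Kasteleyn clusters without regard to the constraint, distributes them over the states by solving subset-sum problems, and removes the bias with a Metropolis test. For the Ising model, an independent configuration of $N$ spins is obtained in $N\,\mathrm{polylog}\,N$ operations, at every prescribed magnetization. The dynamic exponent is thus $z=0$, against the measured $z=0.38$ of Bikker and Barkema. For $Q=3$ and $4$, at or near equal densities, the exponent is at most that of the unconstrained Swendsen–Wang algorithm.

## I. Introduction

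At a critical point, the cost of an independent sample of a lattice model with $N$ sites and linear size $L$ typically grows as $NL^z$. Single-spin updates of the Ising model have $z\approx2$, and the cluster algorithm of Swendsen and Wang [1] does far better. However, it does not conserve the number of spins in each state, as the simulation of a lattice gas of fixed composition requires.

Bikker and Barkema [2] overcame this by exchanging states between groups of clusters of equal total size. For the critical Ising model at equal densities they measured $z=0.38\pm0.01$ in two dimensions and $z=0.66\pm0.02$ in three. Both values exceed the unconstrained ones that they quote, $0.25$ and $0.54$. The geometric cluster algorithm of Heringa and Blöte [3] also conserves the magnetization (Ref. [2] quotes $z=0.21$ for it), and the tethered algorithm [4] constrains it softly. All of these exponents are numerical estimates.

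Rigorous samplers at fixed magnetization exist for graphs of bounded degree [5,6]. Below the critical temperature of the regular tree they need the magnetization to exceed a positive threshold, and the critical point of the square lattice lies in that regime. Jain, Perkins, Sah and Sawhney [7] used local limit theorems to sample matchings and independent sets of given size in quasi-linear time, in noncritical regimes. Without a constraint, the zero-field Ising model can be sampled in about $N^2$ operations on sparse graphs [8], and in near-linear time up to the tree threshold [9]. On the square lattice, Pfaffian methods take $N^{3/2}$ operations [10], or somewhat fewer with fast matrix multiplication. Imposing equal densities at criticality by rejection costs a further factor $N^{15/16}$.

Here we show that in two dimensions the constraint costs only logarithmic factors. Critical configurations contain clusters of all sizes, so a typical cluster configuration can be fitted to the prescribed densities with nearly the correct statistical weight. For the Ising model we also remove the slowing down of the unconstrained step, uniformly in an external field. This gives $z=0$ at every density.

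Section II describes the algorithm and proves its correctness. Section III states and proves the bounds on its running time, and Sec. IV lists what remains open.

## II. Cluster algorithms

### A. The unconstrained model

The lattice is the $L\times L$ torus, with $N=L^2$. A configuration has weight $\exp[\beta\sum_{\langle i,j\rangle}\delta(\sigma_i,\sigma_j)]$, where $e^\beta=1+\sqrt Q$. For $Q=2$ we write the states as $\pm1$, put $M=\sum_i\sigma_i$, and allow an extra factor $e^{hM}$ with $h\ge0$. For $Q>2$ there is no field.

Call this measure $\mu$. Let $p$ be the probability that the numbers of spins in the $Q$ states equal $n=(n_1,\dots,n_Q)$, and let $\mu_n$ be $\mu$ conditioned on that event. Note that $\mu_n$ does not depend on $h$.

As in Refs. [1,11], bonds $\omega$ are drawn by opening each edge between equal spins with probability $1-e^{-\beta}$. At $h=0$ the bonds follow the Fortuin–Kasteleyn (FK) measure. Given $\omega$, its clusters $\mathcal C$ have independent states, with probabilities $q_i(\mathcal C)=1/Q$ in zero field and $q_\pm(\mathcal C)=e^{\pm h|\mathcal C|}/(2\cosh h|\mathcal C|)$ for the Ising model. We write $\nu$ for the joint law of $(\omega,\sigma)$ conditioned on the counts $n$.

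### B. Density-conserving cluster algorithm

Let $P$ be any update in detailed balance with $\mu$, such as a Swendsen–Wang step. One *move* acts on a pair $(\omega,\sigma)$ with counts $n$ as follows.

1. Give the clusters of $\omega$ independent states with probabilities $q_i$, apply $P$ a number $k$ of times, and draw new bonds $\omega'$.
2. For $i=1,\dots,Q-1$, select each unassigned cluster of $\omega'$ with probability $q_i/(q_i+\dots+q_Q)$, independently but conditioned on the selected clusters having total size $n_i$. Give them state $i$, and let $w_i$ be the probability of the conditioning event. The remaining clusters get state $Q$. Call the result $\sigma'$, and put $W'=w_1\cdots w_{Q-1}$. If some $w_i$ vanishes, the proposal fails and $W'=0$.
3. Accept $(\omega',\sigma')$ with probability $\min(1,W'/W)$, where $W$ is the same product evaluated for $(\omega,\sigma)$.

An *update* of a spin configuration consists of drawing its bonds and making $T$ moves. The product $W$ is a weight of Rosenbluth type [12].

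Step 2 takes $O(N\log^2N)$ operations. If $f_{\mathcal C}$ is the selection probability, then $w_i$ is a coefficient of $\prod_{\mathcal C}(1-f_{\mathcal C}+f_{\mathcal C}X^{|\mathcal C|})$. We form this product along a balanced binary tree by fast Fourier transform. We then descend the tree, splitting the required total between the two children in proportion to the product of their coefficients.

To check detailed balance, let $\nu_0$ be the law of the outcome of step 2, failures included, when $\omega'$ has its unconstrained equilibrium law. Step 2 returns a given admissible assignment with probability $\prod_{\mathcal C}q_{\sigma'(\mathcal C)}(\mathcal C)/W'$. Hence

$$\nu=W\nu_0/p. \tag{1}$$

Steps 1 and 2 define a kernel $\Pi$ that is reversible for $\nu_0$. The probability flow from $x$ to $y\ne x$ is therefore

$$\nu_0(x)\,\Pi(x,y)\min(W_x,W_y)/p, \tag{2}$$

which is symmetric. So moves are reversible for $\nu$, and updates are reversible for $\mu_n$.

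The algorithm is ergodic, since $\omega'$ may be empty, and step 2 can then return any configuration with counts $n$. Both arguments hold on any graph and at any temperature.

## III. Computational properties

Running times count operations on real numbers and draws of uniform random numbers. For an accuracy $0<\varepsilon<1/2$ we put $\lambda=\log(N/\varepsilon)$.

Let $\Lambda_r=[-r,r]^2$, and let $\pi_1(r)$ be the probability that the origin is joined to distance $r$ in the critical FK model on the plane. Put $s(r)=r^2\pi_1(r)$. Then $s(L)$ is the scale on which the counts fluctuate in the unconstrained zero-field model.

**Theorem 1.** *Let $Q=2$. For every $L$ and every attainable magnetization $m$, one can generate a configuration with $M=m$, whose law is within $\varepsilon$ of $\mu_n$ in total variation, in expected time $O(N\lambda^C)$. The constants are absolute.*

**Theorem 2.** *Let $Q\in\{2,3,4\}$ and $h=0$. Fix $\kappa$, and suppose that $|n_i-N/Q|\le\kappa s(L)$ for all $i$. Let $\tau$ be the inverse absolute spectral gap of $P$. For suitable $k=O(\tau\lambda)$ and $T=O(\lambda^Q)$, configurations $\sigma^{(0)},\sigma^{(1)}$ that are one update apart in equilibrium satisfy*

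$$\big|\mathrm{Cov}\big(g(\sigma^{(0)}),f(\sigma^{(1)})\big)\big|\le\varepsilon\,\|f\|_\infty\|g\|_\infty$$

*for all $f,g$. An update costs $O(\tau\lambda^{Q+1})$ steps of $P$ and $O(N\lambda^{Q+2})$ further operations.*

Take $\varepsilon$ to be a negative power of $N$. Theorem 1 then says that $z=0$. Theorem 2 says that one update decorrelates every observable whose range and inverse variance are bounded by powers of $N$. With $P$ the Swendsen–Wang step, the conserving algorithm thus has $z$ at most the exponent of the Swendsen–Wang relaxation time.

Sections III A–C prove Theorem 2. Sections III D and E construct the unconstrained Ising sampler, and Sec. III F proves Theorem 1. The positive constants $c,C$ may change from line to line. They may depend on $Q$, on $\kappa$, and on a bound $h_0$ for the field that is fixed in Sec. III F. Bounded $L$ can be treated by enumeration, so we take $L$ large.

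### A. Known estimates

We use the FKG, Griffiths and GHS inequalities, the Markov property and monotonicity of FK measures, and the following published results.

**(E1)** For critical FK models with $Q\le4$, a rectangle of width $r$ and bounded aspect ratio is crossed lengthwise by an open path with probability at least $c$, whatever the bonds at distance greater than $r$. The same holds for dual paths [13]. For $Q=2$ the boundary condition may be placed on the rectangle itself [14].

**(E2)** For $r\le R$ we have $c(R/r)^c\le\pi_1(r)/\pi_1(R)\le C(R/r)^{1/2}$. The probability that the origin is joined to distance $r$ is of order $\pi_1(r)$, whatever the bonds outside $\Lambda_{2r}$ [15, Sec. 2]. For $Q=2$, $\pi_1(r)$ is of order $r^{-1/8}$ [14].

**(E3)** For every $\delta>0$ there is an $R_0$ with the following property. In the critical Ising model on the plane with field $h>0$, if $R\ge R_0\max(1,h^{-8/15})$, then a circuit of plus spins in $\Lambda_{3R}$ surrounds $\Lambda_R$ with probability at least $1-\delta$ [16, Secs. 1.3 and 3].

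**(E4)** On any finite ferromagnetic Ising graph, for fields $g$ of arbitrary sign and fields $g'$ with values in $[0,\infty]$,

$$\langle\sigma_o\rangle_{g+g'}-\langle\sigma_o\rangle_{g-g'}\le\langle\sigma_o\rangle_{g'}-\langle\sigma_o\rangle_{-g'}$$

at every site $o$ [17, Theorem 1.1].

By (E2), we may replace $s$ by a comparable increasing function, and we take $s(r)=r^{15/8}$ for $Q=2$. We put $v(r)=s(r)L/r$.

Two sites at distance $r$ are connected with probability at most $C\pi_1(r)^2$. Summing with (E2) gives

$$\mathbb E\sum_{\mathcal C}|\mathcal C|^2\le Cs(r)^2 \tag{3}$$

in the free box $\Lambda_r$, and on the torus with $r=L$. In the free box, (E1), (E2) and FKG show that on average at least $cs(r)$ sites of $\Lambda_{r/8}$ are joined to the outermost open circuit in $\Lambda_{r/4}\setminus\Lambda_{r/8}$. By (3) and the second moment method, the largest cluster has size at least $cs(r)$ with probability at least $c$.

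For the Ising model, define $\xi=\min\big(L,\max(1,\lfloor h^{-8/15}\rfloor)\big)$. For all $Q$ we set $\xi=L$ when $h=0$. In a rectangle of side $O(r)$ with arbitrary boundary spins and zero field,

$$\mathbb E\,e^{tM}\le\exp\big[C|t|s(r)+Ct^2s(r)^2\big]. \tag{4}$$

On the torus in a field,

$$\mathbb EM\le CN\xi^{-1/8},\qquad \mathrm{Var}\,M\le Cv(\xi)^2. \tag{5}$$

These are standard consequences of GHS [18]. For (4) with $t>0$, pass to plus boundary spins, where the mean is at most $Cs(r)$ and the variance, at most $Cs(r)^2$, decreases with the field. For the mean in (5), surround a site by a plus box of side about $\xi$ and use concavity in $h$. For the variance, use $\mathrm{Var}\,M\le\mathbb EM/h$ if $\xi<L$, and the zero-field bound (3) if $\xi=L$.

### B. Size of the weights

Let $r_0\le L/10$ be a power of two. A family of clusters is *$r_0$-rich* if it contains at least $cN$ single sites and, for each $r=1,2,4,\dots,r_0$, at least $c(L/r)^2$ clusters with sizes in $[a_1s(r),a_2s(r)]$.

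**Lemma 1.** *For suitable constants $a_1,a_2,c$, the clusters in state $Q$ are $r_0$-rich with probability at least $1-Ce^{-c(L/r_0)^2}$ in each of these cases:*

*(i) $h=0$;*

*(ii) $h=0$, conditioned on no cluster being larger than $b=a_2s(r_0)$;*

*(iii) $Q=2$, $h\le h_0$ and $r_0\le\xi$.*

*Proof.* Pack $c(L/r)^2$ disjoint translates of $\Lambda_{4r}$ into the torus, and condition on the bonds outside one of them. By (E1), with probability at least $c$ no open path joins $\Lambda_r$ to the outside of $\Lambda_{2r}$. The conditioning in (ii) is on a decreasing event, so it only raises this probability.

Now reveal the clusters that leave $\Lambda_{2r}$. The unrevealed set $U$ satisfies $\Lambda_r\subset U\subset\Lambda_{2r}$ and carries the free FK measure. By monotonicity in $U$, its largest cluster has size at least $a_1s(r)$ with probability at least $c$. By (3), it exceeds $a_2s(r)$ with probability at most $C/a_2^2$. For large $a_2$, its size thus lies in the required range with probability at least $c/2$. This outcome implies the condition that (ii) imposes on $U$, so the bound holds in that case too. The cluster has state $Q$ with probability $1/Q$.

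In case (iii), condition also on the spins on and outside the boundary of the box. At zero field, the bonds inside follow the wired measure, conditioned on the decreasing event that unequal boundary spins are not joined. This does not constrain $U$, so the success event $\mathcal S$ again has probability at least $c$. Since $hs(r)\le C$, the Cauchy–Schwarz inequality and (4) give, in the box,

$$\mathbb P_h(\mathcal S)\ge\frac{\mathbb P_0(\mathcal S)^2}{\mathbb E_0e^{hM}\;\mathbb E_0e^{-hM}}\ge c.$$

In all cases the number of successful boxes dominates a binomial variable of mean $c(L/r)^2$. Single sites are treated in the same way, by closing the four edges at a site. Chernoff's bound, summed over $r$, completes the proof. ∎

Next we show that rich families have smooth subset sums. Smoothing by FK clusters was used for the continuum magnetization in Ref. [18], and a local limit theorem was used for sampling in Ref. [7].

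**Lemma 2.** *Give the clusters of a family independent states out of $d+1\le Q$ possibilities, and let $S\in\mathbb Z^d$ list the total sizes in the first $d$ states. Suppose that each member of an $r_0$-rich subfamily takes every state with probability at least $c$.*

*(a) For all $y$, $\mathbb P(S=y)\le Cv(r_0)^{-d}$.*

*(b) Suppose also that the covariance of $S$ has eigenvalues of order $V^2$, with $cv(r_0)\le V\le Cs(L)$, and that the third absolute central moments of the summands add up to at most $CV^2s(r_0)$. If $L/r_0$ exceeds a large constant, then $\mathbb P(S=y)\ge cV^{-d}$ for all $y\in\mathbb Z^d$ within distance $CV$ of $\mathbb ES$.*

*Proof.* Let $\Phi(\theta)$ be the characteristic function of $S$ on $[-\pi,\pi]^d$, with $|\theta|$ the maximum norm. A member of the rich subfamily with $|\mathcal C||\theta|\le\pi$ contributes to $|\Phi|$ a factor at most $\exp(-c|\mathcal C|^2|\theta|^2)$. For $a_2s(r_0)|\theta|\le\pi$, this gives $|\Phi|\le\exp(-cv(r_0)^2|\theta|^2)$.

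For larger $\theta$, take the largest dyadic $r<r_0$ with $a_2s(r)|\theta|\le\pi$. Then $s(r)|\theta|\ge c$, so $|\Phi|\le e^{-c(L/r)^2}$. The set of $\theta$ leading to a given $r$ has volume at most $Cs(r_0)^{-d}(r_0/r)^{2d}$. If there is no such $r$, the single sites give $|\Phi|\le e^{-cN}$. Summing over $r$, we obtain (a) by Fourier inversion. For each fixed $\gamma>0$ we also obtain

$$\int_{|\theta|\ge\gamma/s(r_0)}|\Phi|\,d\theta\le Cs(r_0)^{-d}e^{-c_\gamma(L/r_0)^2}. \tag{6}$$

For (b), take $\gamma$ small. On $|\theta|\le\gamma/s(r_0)$, the Berry–Esseen estimate [19, Ch. V, Lemma 1], applied in the direction of $\theta$, bounds the difference between $\Phi$ and the matching Gaussian characteristic function by $CV^2s(r_0)|\theta|^3e^{-cV^2|\theta|^2}$. This integrates to at most $CV^{-d}r_0/L$.

Since $cL/r_0\le V/s(r_0)\le C(L/r_0)^2$, both (6) and the corresponding Gaussian tail are $o(V^{-d})$ as $L/r_0\to\infty$. So $\mathbb P(S=y)$ equals the Gaussian density up to an error $o(V^{-d})$. ∎

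We consider two settings:

- **(Z)** $h=0$ and $|n_i-N/Q|\le\kappa s(L)$ for all $i$.
- **(F)** $Q=2$, the target magnetization satisfies $m>\kappa_0s(L)$ for a large constant $\kappa_0$, and $h\le h_0$ is such that $1/4\le\mu(M\ge m)\le3/4$.

**Proposition 1.** *In both settings $p\ge cv(\xi)^{-(Q-1)}$, and*

$$\nu(W>Bp)\le\varepsilon\qquad\text{for } B=C\lambda^{Q-1}. \tag{7}$$

*Proof. The bound on $p$ in (Z).* Choose $r_0$ so that $\Theta=L/r_0$ is of the order of a large constant, depending on $\kappa$. Cover the torus by $O(\Theta^2)$ translates of $\Lambda_{r_0}$. For each, the event that no cluster meeting it is larger than $b$ is decreasing. It has probability at least $c$, by the proof of Lemma 1. By FKG, no cluster at all is larger than $b$ with probability at least $c^{\Theta^2}$.

Condition on this. By Lemma 1(ii), and by (3) with FKG, the clusters are then $r_0$-rich and satisfy $\sum|\mathcal C|^2\le Cs(L)^2$ with probability at least $1/2$. Here $C$ does not depend on $\Theta$.

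Set aside half of the $c\Theta^2$ clusters guaranteed at scale $r_0$. By (E2), their total size satisfies

$$N_0\ge c\Theta^2s(r_0)\ge c\Theta^cs(L)\ge Q\kappa s(L).$$

The numbers $n_i-(N-N_0)/Q$ are therefore nonnegative, and they add up to $N_0$. Assigning the set-aside clusters in order matches each of these numbers to within $b$. That assignment has probability at least $Q^{-C\Theta^2}$.

The other clusters are still rich, with $c$ halved, and they must hit a point within $b$ of their mean. Lemma 2(b) applies to them with $d=Q-1$ and $V^2=\sum|\mathcal C|^2$, since no size exceeds $b$. They succeed with probability at least $cs(L)^{-(Q-1)}$, and $s(L)=v(L)$.

*The bound on $p$ in (F).* Chebyshev's inequality and (5) give $|m-\mathbb EM|\le Cv(\xi)$. Hence $m\le C(L/\xi)^{1/8}s(L)$, and a large $\kappa_0$ forces $L/\xi$ to be large. Take $r_0\in(\xi/2,\xi]$, and put

$$Y=\mathbb E[M\mid\omega]=\sum_{\mathcal C}|\mathcal C|\tanh h|\mathcal C|.$$

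We have $Y\ge0$ and $\mathrm{Var}\,Y\le\mathrm{Var}\,M$. So, with probability at least $1/2$, the clusters are $r_0$-rich, $|Y-m|\le Cv(\xi)$, and $Y\le CN\xi^{-1/8}$. For such $\omega$, using $1/h\le Cs(\xi)$,

$$V^2=\sum_{\mathcal C}\frac{|\mathcal C|^2}{\cosh^2h|\mathcal C|}\le\frac Yh\le Cv(\xi)^2,\qquad \sum_{\mathcal C}\frac{|\mathcal C|^3}{\cosh^2h|\mathcal C|}\le\frac{CY}{h^2}\le Cv(\xi)^2s(\xi).$$

The first sum is the conditional variance of $M$, and the second bounds the third moments up to a constant. Richness gives $V\ge cv(\xi)$. Lemma 2(b) now yields $p\ge c/v(\xi)$.

*The bound on $W$.* Let $r_0$ be the largest power of two not exceeding $\min(\xi,L/(C\sqrt\lambda))$. If there is none, then $N\le C\lambda$, and (7) follows from $W\le1$ and $p\ge cN^{-(Q-1)}$.

Otherwise, for large $C$, Lemma 1 shows that the clusters in state $Q$ fail to be $r_0$-rich with probability at most $\varepsilon p$. Under $\nu$ this probability is at most $\varepsilon$. Clusters in state $Q$ are unassigned at every stage of step 2. If they are rich, Lemma 2(a) with $d=1$ therefore gives $w_i\le C/v(r_0)\le C\sqrt\lambda/v(\xi)$ for every $i$. Multiplying these bounds proves (7). ∎

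### C. Decorrelation

Call a move *ideal* if its proposal is an independent draw from $\nu_0$. Run two chains of ideal moves with the same proposals and the same uniform numbers in step 3, both starting with $W\le Bp$. (A chain with $W=0$ accepts any proposal.)

A proposal with $W>Bp$ is accepted by both chains, so both keep $W\le Bp$ until they coalesce. By (1) and (7), each move makes them coalesce with probability at least

$$\mathbb E_{\nu_0}\min(1,W/Bp)\ge\nu(W\le Bp)/B\ge1/(2B).$$

After $T=\lceil2B\log(1/\varepsilon)\rceil$ moves, they have coalesced except with probability $\varepsilon$. Equation (1) also gives $\nu_0(W>Bp)\le\varepsilon$. Two conclusions follow.

- Started from $\nu_0$, the ideal chain is within $3\varepsilon$ of $\nu$ after $T$ moves.
- In equilibrium, covariances across $T$ ideal moves are at most $6\varepsilon\|f\|_\infty\|g\|_\infty$.

*Proof of Theorem 2.* Let $\Gamma$ and $\Gamma_0$ be the kernels of a real and of an ideal move, and let $\Pi_0$ be averaging over $\nu_0$. The kernel $\Pi$ is $P^k$ composed with conditional expectations. Hence $\Delta=\Pi-\Pi_0$ has norm at most $e^{-k/\tau}$ on $L^2(\nu_0)$.

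Write $\chi_t$ for the indicator of $W>t$, so that $\min(W_x,W_y)=\int_0^\infty\chi_t(x)\chi_t(y)\,dt$. By (2),

$$\langle g,(\Gamma-\Gamma_0)f\rangle_\nu=\frac1p\int_0^\infty\Big[\langle g\chi_t,\Delta(f\chi_t)\rangle_{\nu_0}-\langle gf\chi_t,\Delta\chi_t\rangle_{\nu_0}\Big]dt .$$

Since $\int\nu_0(W>t)\,dt=p$, this is at most $2e^{-k/\tau}\|f\|_\infty\|g\|_\infty$ in absolute value. Both kernels are self-adjoint and contract the maximum norm. Telescoping $\Gamma^T-\Gamma_0^T$ therefore multiplies the bound by at most $T$. Take $k=\lceil\tau\log(T/\varepsilon)\rceil$, and replace $\varepsilon$ by $\varepsilon/8$. ∎

### D. Ising blocks in zero field

Theorem 1 needs fast unconstrained samples in a field. We first prove an auxiliary result for zero field. It combines Pfaffian nested dissection [10] with the capacitance-matrix and multipole ideas of numerical analysis [20].

**Lemma 3.** *The critical zero-field Ising model in a rectangle with sides between $\ell/2$ and $\ell$, with arbitrary boundary spins, can be sampled exactly in expected time $O(\ell^2\log^7\ell)$.*

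*Proof.* We sample the domain walls. These are edges in a rectangle $\mathcal R$ of dual sites, each of weight $x=\sqrt2-1$, and the edges leaving $\mathcal R$ are prescribed. Halve the longer side of $\mathcal R$, decide the edges across the cut one at a time, and recurse in the two halves. Aspect ratios stay at most 3. It suffices to decide each edge of a rectangle of size $\ell$ in expected time $O(\ell\log^6\ell)$, after $O(\ell^2\log\ell)$ preparation.

*The conditional probability.* Give each dual site four terminals: right, left, up and down. Kasteleyn's antisymmetric matrix $K$ on the terminals [21] has the Fourier symbol

$$\hat K=\begin{pmatrix}0&1+xe^{i\theta_1}&-1&-1\\-1-xe^{-i\theta_1}&0&1&-1\\1&-1&0&1+xe^{i\theta_2}\\1&1&-1-xe^{-i\theta_2}&0\end{pmatrix}.$$

At the critical value of $x$,

$$\det\hat K=2x^2(4-2\cos\theta_1-2\cos\theta_2). \tag{8}$$

On a rectangle with arbitrary edge weights, $\pm\mathrm{Pf}\,K$ is the generating polynomial of the even subgraphs [21].

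Restrict $K$ to $\mathcal R$, delete the terminals of edges known to be walls, and set to zero the entries of edges known not to be walls. Call the result $K'$. Let $O$ be the set of sites that lost an odd number of terminals. Let $Z_O$ be the total weight of the sets of undecided edges whose sites of odd degree form $O$.

Apply Kasteleyn's identity to $\mathcal R$ with one layer added, and extract the coefficient that fixes the decided edges and one completion of the walls in that layer. This gives $|\mathrm{Pf}\,K'|=Z_O>0$. The next edge, with terminals $t_1,t_2$, is thus a wall with probability $x|K'^{-1}(t_1,t_2)|$.

*Stability.* Delete two more terminals, at sites $y$ and $y'$, and expand the Pfaffian over the undecided edges. Each site contributes $\pm1$ if an even number of its terminals remain, and zero otherwise. The corresponding entry of $K'^{-1}$ is therefore bounded in absolute value by

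$$\frac{Z_{O\triangle\{y\}\triangle\{y'\}}}{Z_O}=\frac{\langle\sigma_O\sigma_y\sigma_{y'}\rangle}{\langle\sigma_O\rangle}\le\frac1{\langle\sigma_y\sigma_{y'}\rangle}.$$

Here $\sigma_O=\prod_{y\in O}\sigma_y$, the averages refer to the free critical Ising model on the undecided edges, and the last step is Griffiths' inequality.

This graph consists of two rectangles of bounded aspect ratio, joined by at least one edge. Any two of its sites can be linked using that edge and $O(\log\ell)$ crossings of dyadic rectangles. By (E1) and FKG, $\langle\sigma_y\sigma_{y'}\rangle\ge\ell^{-C}$. Hence $\|K'^{-1}\|\le\ell^C$, for all boundary spins and all earlier decisions.

*Reduction to the boundary.* We must solve $K'\psi=e$, where $e$ is the unit vector at $t_2$. Embed $\mathcal R$ in an antiperiodic torus whose side is a power of two between $20\ell$ and $40\ell$. Let $G$ be the inverse of $K$ there. By (8), its entries are $O(\ell^2)$, and a fast Fourier transform tabulates them.

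Let $\Sigma$ be the set of terminals within distance 2 of the cut or of the boundary of $\mathcal R$. If $\rho$ is supported on $\Sigma$, the restriction of $G\rho$ to the surviving terminals satisfies every equation of $K'\psi=e$ outside $\Sigma$. There remain $O(\ell)$ equations for $\rho$, which involve only the entries of $G$ near $\Sigma$.

These equations have a solution of norm at most $\ell^C$, namely $\rho=K\psi$ with $\psi$ extended by zero. By stability, any $\rho$ that satisfies them to within $\delta$ determines $\psi$ to within $\ell^C\delta$.

*Compression.* By (8) and Cramer's rule, each entry of $G$ is a discrete harmonic function of either site when the two sites are at distance at least 2.

A harmonic function $f$ on a square of side $D$ is a sum of four series, one for each side, of the form

$$\sum_{1\le j<D}c_j\sin(\pi jy_1/D)\,\frac{\sinh\gamma_jy_2}{\sinh\gamma_jD},\qquad\cosh\gamma_j=2-\cos(\pi j/D),$$

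with $|c_j|\le2\max|f|$. In the middle third of the square, the $j$th term is at most $2e^{-cj}\max|f|$.

Now take the pairs of dyadic squares of equal side $2^i$ whose distance is at least $4\cdot2^i$, while their parents do not have this property. Each pair of sites belongs to exactly one such pair of squares, unless the sites are at bounded distance. Let $\delta$ be a fixed negative power of $\ell$. Truncating the series approximates each corresponding block of $G$, to within $\delta$, by $O(\log\ell)$ terms of rank one, with entries at most $\ell^C$.

Near $\Sigma$ there are $O(\ell/2^i)$ pairs at scale $2^i$, and each takes $O(4^i\log\ell)$ operations to compute. The preparation thus costs $O(\ell^2\log\ell)$.

*Solution.* Order the sites by their level $y_1+y_2$. The set $\Sigma$ lies along five horizontal and vertical lines. Each level therefore contains $O(1)$ of its sites, and lies in the range of levels of $O(1)$ pairs of squares per scale. So only $O(\log^2\ell)$ terms of rank one are active at any level.

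For each term $fg^{\mathsf T}$ and each level in its range, introduce two unknowns: the partial sum of $g^{\mathsf T}\rho$ up to that level, and a copy of the full sum. The equations that define them couple only adjacent levels. The compressed system then becomes a banded system $\mathcal AX=e$, of size $O(\ell\log^2\ell)$ and bandwidth $O(\log^2\ell)$. Some $X$ of norm at most $\ell^C$ has residual at most $\ell^C\delta$.

Minimize $\|\mathcal AX-e\|^2+\delta^2\|X\|^2$ by banded Cholesky factorization, in $O(\ell\log^6\ell)$ operations. The minimizer also has norm at most $\ell^C$ and residual at most $\ell^C\delta$. Its component $\rho$ thus satisfies the uncompressed equations to within $\ell^C\delta$. All these exponents are independent of $\delta$, so a suitable $\delta$ gives the wall probability to within $\ell^{-6}$.

Compare this value with a uniform random number. If they differ by at most $\ell^{-6}$, compute the probability exactly by Gaussian elimination, in $O(\ell^6)$ operations. The decision is then exact, and the expected extra cost is $O(1)$. ∎

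### E. The Ising model in a field

The following consequence of (E4) holds for all fields and boundary spins.

**Lemma 4.** *Consider Ising spins in a region $U$, with fixed spins outside. Let $A\subset U$, and let $A'$ be a set of fixed sites. Let $u$ be the probability that $A$ is joined to $A'$ in the zero-field FK model on $U\cup A'$, with $A$ and $A'$ each wired. For any spins on $A'$, the law of the spins on $A$ is at least $[(1-u)/(1+u)]^2$ times their law when $A'$ is all minus.*

*Proof.* Let $Z(\alpha,\alpha')$ be the partition function with spins $\alpha$ on $A$ and $\alpha'$ on $A'$. For a ferromagnet $\log Z$ is supermodular, so

$$I(\alpha,\alpha')=\log\frac{Z(\alpha,\alpha')Z(-,-)}{Z(\alpha,-)Z(-,\alpha')}$$

lies between $0$ and $I(+,+)$. The law given $\alpha'$ is the law given minus spins, reweighted by $e^I$. It is therefore at least $e^{-I(+,+)}$ times the latter.

Contract $A$ and $A'$ to two single spins, and treat the other fixed spins as fields. The effective coupling between the two spins is $I(+,+)/4$. Add a field on the first that cancels its effective field, and apply (E4) with $g'=\infty$ on the second. This gives $\tanh[I(+,+)/4]\le u$, which proves the claim. ∎

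If the distance from $A$ to $A'$ is comparable to the diameter of $U\cup A'$, then $u\le1-c$. Indeed, boundedly many small boxes cover the sites halfway between them, and by (E1) and FKG all of these boxes are surrounded by dual circuits with probability at least $c$.

**Lemma 5.** *Let $0<h\le h_0$ and $D_1=C\xi\lambda$, with $C$ large. In a rectangle in the torus, changing the boundary spins changes the law of the spins at depth at least $D_1$ by at most $C(\varepsilon/N)^2$ in total variation.*

*Proof.* We may assume $\xi<L$. Let $R$ be a large multiple of $\xi$. By Lemma 4, the law on $\Lambda_{3R}$ in the plane is at least $c$ times its law under minus spins outside $\Lambda_{6R}$. So under minus boundary spins the circuit in (E3) is absent with probability at most $\delta/c$. By FKG, the same holds for any spins outside $\Lambda_{6R}$.

Give the rectangle minus boundary spins, and tile it with translates of $\Lambda_R$. A minus path from the boundary to depth $D_1$ passes through a chain of at least $cD_1/R$ tiles, all at depth greater than $7R$. None of these is surrounded by its plus circuit, and a fixed fraction of them have disjoint boxes $\Lambda_{6R}$. Counting chains, such a path has probability at most $N(C\delta^c)^{cD_1/R}\le(\varepsilon/N)^2$ when $\delta$ is small.

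Now couple this measure monotonically with the one for any other boundary spins, revealing the minus cluster of the boundary in the lower configuration. That cluster is bordered by sites that are plus in both configurations. Beyond it, the two can be made equal. ∎

**Proposition 2.** *For $Q=2$ and $0\le h\le h_0$, the measure $\mu$ can be sampled to within $\varepsilon$ in expected time $O(N\lambda^C)$.*

*Proof.* We build the sampler on three scales. The second step adapts the block recursion of Ref. [22], and the third adapts the passage from weak to strong mixing of Ref. [23].

*Small blocks.* Let $\ell=\max(10,\lfloor\xi/\lambda\rfloor)$. A block has sides between $\ell/2$ and $\ell$. If $\ell=10$, resample it by enumeration. Otherwise draw zero-field samples with Lemma 3, and accept each with probability $\min(1,e^{hM-C_1})$, where $M$ is the magnetization of the block.

Since $\lambda hs(\ell)\le1$, Eq. (4) gives $\mathbb E_0e^{\pm\lambda hM}\le C$. The acceptance rate is therefore bounded below, and truncating at $hM=C_1$ causes an error at most $Ce^{-(\lambda-1)C_1}$. For large $C_1$ this is negligible, even when summed over $N\lambda^C$ block updates. So we may treat block updates as exact.

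*Intermediate regions.* Consider a rectangle, cylinder or torus $U$ with sides between $\ell/2$ and $\xi\lambda^{O(1)}$. Cover its longer direction by two overlapping intervals or arcs, each of two thirds of its length. This defines regions $U_1$ and $U_2$.

If we resample $U_1$ and then $U_2$, the result depends only on the spins in $U\setminus U_2$ after the first step. By Lemma 4, with $A=U\setminus U_2$ and $A'=U\setminus U_1$, any two starting configurations can be coupled with probability at least some constant $c_0>0$.

Suppose that each $U_i$ can be equilibrated to within $c_0/8$, from any start, by a sequence of block updates. One pass then contracts total variation distance by a factor $1-c_0/2$, and it preserves the conditional measure on $U$. A bounded number of passes thus equilibrates $U$ to within $c_0/8$.

The recursion reaches blocks after $O(\log\lambda)$ levels, so it uses $\lambda^C$ block updates. Repeating it $O(\lambda)$ times reduces the error to $(\varepsilon/N)^2$. The cost is at most $\xi^2\lambda^C$.

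*The torus.* Let $D_2=CD_1\lambda$. If $L\le4D_2$, the previous step suffices; this includes $h=0$. Otherwise draw a grid with spacings between $D_2$ and $2D_2$. From an arbitrary start, resample the following intermediate regions, in this order:

1. The cells of the grid.
2. The corridors, which consist of the sites within $D_1$ of a grid segment and more than $2D_1$ along it from both of its ends.
3. The squares of radius $D_2/3$ around the grid vertices.

Couple this procedure with a copy that starts in equilibrium. By Lemma 5, after stage 1 the copies agree at distance at least $D_1$ from the grid. The boundary spins of a corridor then differ only at its two ends.

Apply Lemma 4 with $A'$ equal to these ends, and $A$ equal to the part of the corridor more than $D_2/4$ from the vertices. By (E1), each stretch of length $O(D_1)$ is cut by a dual path with conditional probability at least $c$. Hence $u\le Ce^{-cD_2/D_1}\le(\varepsilon/N)^2$.

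After stage 2, the copies therefore differ only inside the squares, and stage 3 makes them equal. The errors add up to $O(\varepsilon^2/N)$, and there are $O(N/D_2^2)$ regions to resample. ∎

### F. Proof of Theorem 1

By symmetry take $m\ge0$, and let $n_-$ be the number of minus spins. Fix a small absolute constant $\rho_0$.

*The dilute case, $1\le n_-\le\rho_0N$.* Regard the minus spins as labelled particles. In one step, remove a random particle and reinsert it according to its conditional law. By rejection, this takes $O(1)$ expected time.

Suppose that two configurations differ in the position of one particle. They coalesce when that particle is chosen. When another is chosen, the two reinsertion laws differ by $O(1/N)$, and a mismatch leaves the configurations a bounded number of steps apart. Their expected distance becomes at most $1-1/n_-+C/N\le1-1/(2n_-)$, for small $\rho_0$. By path coupling [24], $O(N\lambda)$ steps suffice.

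*The choice of field, for $n_->\rho_0N$.* If $m\le\kappa_0s(L)$, take $h=0$, which is setting (Z).

Otherwise note that $\mu(M\ge m)$ is increasing in $h$, with derivative at most $N$. It is at most $1/2$ at $h=0$. It is at least $3/4$ at some $h_0$ that depends only on $\rho_0$, since each spin is minus with probability at most $Ce^{-2h}$.

Bisect $[0,h_0]$. At each trial value, estimate $\mu(M\ge m)$ to within $1/16$ from $O(\lambda)$ samples of Proposition 2, and stop when the estimate lies in $[3/8,5/8]$. Except with probability $\varepsilon$, this ends after $O(\log N)$ rounds, in setting (F).

*The cluster moves.* Start from a proposal drawn from $\nu_0$, and make $T=O(\lambda^2)$ ideal moves. Each takes its bonds from a fresh sample of Proposition 2, of accuracy $\varepsilon/T$. By Proposition 1 and Sec. III C, the final spins are within $O(\varepsilon)$ of $\mu_n$. If the procedure fails, output any configuration with $M=m$. The total expected time is $O(N\lambda^C)$, and rescaling $\varepsilon$ completes the proof. ∎

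## IV. Summary and future work

The critical two-dimensional Ising model can be sampled at any fixed magnetization in time linear in the number of spins, up to logarithmic factors. This replaces the measured exponent $0.38$ of Ref. [2] by a proved exponent $0$, and it extends the result from equal densities to all densities. For three and four states, fixing the densities within their natural range of fluctuation does not increase the dynamic exponent.

The bounds are asymptotic. We have run no simulations and have not optimized the powers of the logarithm, so the size at which the method overtakes that of Ref. [2] is unknown.

The move of Sec. II remains correct in three dimensions and below the critical temperature, but we prove no bound on its efficiency there. In three dimensions, an estimate like (7) would give the analogue of Theorem 2, by the argument of Sec. III C. In the coexistence region, unconstrained proposals rarely contain the required interfaces, and a different proposal will be needed.

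## References

1. R. H. Swendsen and J.-S. Wang, Phys. Rev. Lett. **58**, 86 (1987).
2. R. P. Bikker and G. T. Barkema, Phys. Rev. E **62**, 5830 (2000).
3. J. R. Heringa and H. W. J. Blöte, Phys. Rev. E **57**, 4976 (1998).
4. V. Martin-Mayor and D. Yllanes, arXiv:0903.2022.
5. C. Carlson, E. Davies, A. Kolla and W. Perkins, arXiv:2111.03033.
6. A. Kuchukova, M. Pappik, W. Perkins and C. Yap, arXiv:2405.06209.
7. V. Jain, W. Perkins, A. Sah and M. Sawhney, arXiv:2108.01161.
8. W. Feng, H. Guo and Y. Zhang, arXiv:2609.26197.
9. T. Miao, arXiv:2611.04786.
10. D. B. Wilson, Proc. 8th ACM–SIAM Symposium on Discrete Algorithms, 258 (1997); C. K. Thomas and A. A. Middleton, Phys. Rev. E **80**, 046708 (2009).
11. R. G. Edwards and A. D. Sokal, Phys. Rev. D **38**, 2009 (1988).
12. M. N. Rosenbluth and A. W. Rosenbluth, J. Chem. Phys. **23**, 356 (1955).
13. H. Duminil-Copin, V. Sidoravicius and V. Tassion, Commun. Math. Phys. **349**, 47 (2017).
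14. H. Duminil-Copin, C. Hongler and P. Nolin, Commun. Pure Appl. Math. **64**, 1165 (2011).
15. H. Duminil-Copin and I. Manolescu, arXiv:2011.15090.
16. F. Camia, J. Jiang and C. M. Newman, arXiv:1707.02668.
17. J. Ding, J. Song and R. Sun, arXiv:2107.09243.
18. F. Camia, C. Garban and C. M. Newman, Probab. Theory Relat. Fields **160**, 175 (2014), and arXiv:1307.3926.
19. V. V. Petrov, *Sums of Independent Random Variables* (Springer, 1975).
20. B. L. Buzbee, F. W. Dorr, J. A. George and G. H. Golub, SIAM J. Numer. Anal. **8**, 722 (1971); L. Greengard and V. Rokhlin, J. Comput. Phys. **73**, 325 (1987).
21. P. W. Kasteleyn, J. Math. Phys. **4**, 287 (1963); B. M. McCoy and T. T. Wu, *The Two-Dimensional Ising Model* (Harvard University Press, 1973), Ch. V.
22. E. Lubetzky and A. Sly, Commun. Math. Phys. **313**, 815 (2012).
23. F. Martinelli, E. Olivieri and R. H. Schonmann, Commun. Math. Phys. **165**, 33 (1994).
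24. R. Bubley and M. Dyer, Proc. 38th IEEE Symposium on Foundations of Computer Science, 223 (1997).
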